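\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\K}{\mathcal K}
\newcommand{\NN}{\mathcal N}

\title{The rank of the Gaussian map of a general linear series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the rank of the Gaussian map of a general linear series $g^r_d$ on a general curve of genus $g$, for all values of $g$, $r$ and $d$. The map is injective or surjective, with exactly three exceptions: the canonical series in genus $9$ and $11$, and the complete series of degree $7$ in genus $2$.
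\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g$, let $L$ be a line bundle of degree $d$ on it and let $V\subset H^0(C,L)$ be a subspace of dimension $r+1\geq 2$. The Gaussian map of this linear series is
$$\gamma_V:\wedge^2V\rightarrow H^0(C,K_C\otimes L^{2}),\qquad \sigma\wedge\tau\mapsto \sigma\,d\tau-\tau\,d\sigma .$$
Its source has dimension $\binom{r+1}{2}$ and its target has dimension $2d+g-1$. Its kernel is the space of linear complexes containing all the tangent lines of the image of $C$ in $\PP^r$. For the canonical series, Wahl \cite{wahl1} discovered that surjectivity prevents $C$ from lying on a $K3$ surface. The rank for a general canonical curve was then computed by Ciliberto, Harris and Miranda \cite{chm} and by Ciliberto and Miranda \cite{cm} (see also \cite{voi}). It is maximal unless $g=9$ or $g=11$.

For other line bundles the systematic study of these maps goes back to \cite{wahl2}. Bertram, Ein and Lazarsfeld \cite{bel} proved surjectivity for every complete series of degree $d\geq 3g+2$. Paoletti \cite{pao} gave surjectivity results for the Gaussian maps of two different line bundles on a general curve, and restrictions to general subspaces were studied by Ballico and Ciliberto \cite{bc}. Nonspecial line bundles for which source and target have the same dimension are used in \cite{far2} to construct divisors on $\overline{\mathcal M}_{g,n}$. Much less is known about special line bundles. Farkas, who took up a question of Wahl on this case, proved that on a general curve $\gamma_V$ is injective for every linear series of degree $d\leq g+2$ (\cite[Theorem 1.3]{far1}).

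Our aim is to find the rank of $\gamma_V$ for the general linear series on the general curve, whenever the Brill--Noether number $\rho=g-(r+1)(g-d+r)$ is nonnegative. The same problem for the multiplication map $S^2V\rightarrow H^0(L^{2})$ is the maximal rank conjecture for quadrics, solved in \cite{bal}, \cite{jp}, \cite{lar1}. The main result is its skew-symmetric counterpart.

\begin{theorem}\label{main} (see Theorems \ref{special} and \ref{nonspecial})
Let $g\geq0$, $r\geq1$ and $\rho\geq 0$. The Gaussian map of a general $g^r_d$ on a general curve of genus $g$ has rank
$$\min\left\{\binom{r+1}{2},\ 2d+g-1\right\},$$
unless $(g,r,d)$ is one of $(2,5,7)$, $(9,8,16)$, $(11,10,20)$. In these three cases the rank is smaller by one.
\end{theorem}

The canonical case is not reproved here: we use it as the base of an induction. When $\rho=0$ the theorem applies to every linear series on the general curve.

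\begin{corollary} (see Corollary \ref{rhozero})
Let $s\geq2$ and let $C$ be a general curve of genus $s(r+1)$. The Gaussian map of every $g^r_{r(s+1)}$ on $C$ is injective if $r\leq 6s+3$ and surjective if $r\geq 6s+4$.
\end{corollary}

For these series the result of \cite{far1} quoted above gives injectivity for $r\leq s+2$. As a second application we compute $h^0(\NN_C^*(2))$ for a general linearly normal curve $C\subset\PP^r$ with general moduli (Corollary \ref{conormal}).

The proof is by degeneration. Attaching a secant line raises $\rho$ by one and imposes a double point on a linear system on $C\times C$. For special series, Petri's condition forces this double point to impose the expected number of conditions, so the essential case is $\rho=0$. There the boundary between injectivity and surjectivity moves by six in $r$ when the index of speciality grows by one. We follow it by attaching a curve $D$ of genus four, embedded by logarithmic differentials, together with a number of secant lines. The new conditions on the kernel are double points on $C\times D$ and nine residue conditions coming from the normal bundle of the canonical model of $D$. The key step is to show that they have maximal rank.

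The paper is organized in the following way. Section \ref{s2} describes Gaussian maps on nodal curves and contains two lemmas on their kernels. In section \ref{s3} we attach rational curves, and in section \ref{s4} the curve of genus four. Theorem \ref{main} is proved in section \ref{s5} for special series and in section \ref{s6} for nonspecial ones.

\section{Gaussian maps}\label{s2}

We work over $\CC$ and write $x^+=\max\{x,0\}$. If $\rho\geq0$, the space of $g^r_d$'s on smooth curves of genus $g$ has a unique component dominating $\mathcal M_g$ (\cite{fl}, \cite{gie}, \cite{eh}). A general $g^r_d$ on a general curve is a general point of this component. It has no base points, it has injective Petri map, and it is complete if $g-d+r\geq0$. We denote by $\kappa(g,r,d)$ the dimension of the kernel of its Gaussian map, and we set
$$e(g,r,d)=\binom{r+1}{2}-(2d+g-1).$$
Then $\kappa\geq e^+$, and maximal rank means $\kappa=e^+$. A nonzero decomposable tensor is never in the kernel, so $\kappa=0$ for $r\leq2$. From now on $r\geq3$.

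We will use the following result of \cite{chm} and \cite{cm}.

\begin{theorem}\label{canonical}
The Gaussian map of the canonical series of a general curve of genus $g$ is injective for $g\leq 8$, bijective for $g=10$ and surjective for $g\geq12$. Its kernel has dimension $1$ for $g=9$ and dimension $6$ for $g=11$.
\end{theorem}

Set $V=H^0(\PP^r,\OO(1))$ and $W=V^*$. We regard the elements of $\wedge^2V=H^0(\Omega^1_{\PP^r}(2))$ as skew forms on $W$. By a \emph{curve in $\PP^r$} we mean a morphism $f:X\rightarrow\PP^r$ from a connected nodal projective curve, which contracts no component and whose image spans $\PP^r$. We call it smooth if $X$ is smooth. We write $L=f^*\OO(1)$, and $K_X$ for the dualizing sheaf. The Gaussian map of $f$ is the pull-back
$$\gamma_f:\wedge^2V\rightarrow H^0(X,\Omega^1_X\otimes L^{2}),$$
and we denote its kernel by $\K(f)$. If $u$ is a local lifting of $f$ to $W$, then $\gamma_f(\omega)=\omega(u,du)$. At a smooth point, the identity $\omega(u,u')=0$ implies $\omega(u,u'')=0$. Hence
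\begin{equation}\label{triple}
\omega\in\K(f)\ \Longrightarrow\ \text{the section }\omega(\cdot,u(y))\text{ vanishes to order at least $3$ at $y$}
\end{equation}
for every smooth point $y$. As in \cite{chm}, each node contributes one condition through the torsion of $\Omega^1_X$.

\begin{lemma}\label{node}
A form $\omega$ belongs to $\K(f)$ if and only if $\omega(u,du)=0$ on the smooth locus of $X$ and $\omega(u_x,u_y)=0$ at every node. Here $u_x$ and $u_y$ are the derivatives of $u$ at the node along the two branches.
\end{lemma}

\begin{proof}
At a node $xy=0$ we have $y\,dx=-x\,dy$ and $\Omega^1_X=\CC\{x\}dx\oplus\CC\{y\}dy\oplus\CC\,x\,dy$. Write $u=u_0+a(x)+b(y)$ with $a(0)=b(0)=0$. Then
$$\omega(u,du)=\omega(u_0+a,a')\,dx+\omega(u_0+b,b')\,dy+2\,\omega(a'(0),b'(0))\,x\,dy.\qedhere$$
\end{proof}

A form $\omega$ defines a section of $L\boxtimes L$ on $X\times X$. Given smooth points $p,q\in X$, we say that $\omega$ is \emph{singular at $(p,q)$} if this section has a double point there, that is, if
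$$\omega(u(p),u(q))=\omega(u'(p),u(q))=\omega(u(p),u'(q))=0.$$
Let $\kappa^{(j)}(f)$ be the minimum, over all choices of $j$ pairs of smooth points, of the dimension of the space of forms in $\K(f)$ singular at these pairs. In particular $\kappa^{(0)}(f)=\dim\K(f)$. If $X$ is irreducible, the minimum is attained at general pairs.

In a family of nodal curves the sheaf of relative differentials is flat over the base. So for a family $f_t$ the pairs $(t,\omega)$ with $\omega\in\K(f_t)$ form a closed set, and each $\kappa^{(j)}(f_t)$ is upper semicontinuous.

\begin{lemma}\label{double}
Let $f:C\rightarrow \PP^r$ be a smooth curve of genus at least $2$, admitting no nonconstant map to an elliptic curve. Assume that for general $y\in C$ there is no line bundle $A$ with $h^0(A)\geq2$ and $h^0(L(-3y)\otimes A^{-2})>0$. Then
$$\kappa^{(j)}(f)=(\dim\K(f)-3j)^+\quad\text{for all }j\geq 0.$$
The hypotheses hold if $C$ is a very general curve of genus at least $2$ and $L$ is special.
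\end{lemma}

\begin{proof}
It is enough to prove that a subspace $\mathcal F\subset\K(f)$ of dimension $m\in\{1,2,3\}$ has no nonzero element singular at a general pair. This means that the rational map $\phi:C\times C\dashrightarrow\PP^{m-1}$ defined by $\mathcal F$ is dominant, which is clear for $m\leq2$.

Suppose that $m=3$ and that the image of $\phi$ is a plane curve $Z$. Then $\deg Z\geq2$. Since $\phi(x,y)=\phi(y,x)$, the map $\phi(\cdot,y)$ from $C$ to the normalization $\tilde Z$ is nonconstant for general $y$, and it varies with $y$. By the theorem of de Franchis $\tilde Z$ has genus at most one, so $\tilde Z\cong\PP^1$ by assumption. Let $A=\phi(\cdot,y)^*\OO_{\PP^1}(1)$. By \eqref{triple}, $L(-3y)\otimes A^{-\deg Z}$ is effective, a contradiction.

Finally, a very general curve has simple Jacobian and satisfies Petri's condition. If $L$ is special and $L\otimes A^{-2}$ is effective, then $K_C\otimes A^{-2}$ is effective. When $h^0(A)\geq2$ this produces a nonzero element in the kernel of the Petri map of $A$.
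\end{proof}

Now let $D$ be a smooth nonhyperelliptic curve, canonically embedded, and put $U=H^0(K_D)$. Let $\NN_D$ be its normal bundle, and let $\hat T_y\subset U^*$ be the two-dimensional subspace corresponding to the tangent line at $y$. Then $\NN_D(-1)$ is the quotient of $U^*\otimes\OO_D$ with fibre $U^*/\hat T_y$, and its dual is the subbundle of $U\otimes\OO_D$ with fibre $H^0(K_D(-2y))$. For $\nu\in H^0(\NN_D(-1))$ we denote by $\nu_y\in U^*$ any representative of its value at $y$. The next lemma is a logarithmic form of the relation between $H^0(\NN_D(-1))$ and the Gaussian map found in \cite{wahl1}.

\begin{lemma}\label{residue}
Let $\Gamma=q_1+\dots+q_n$ be a reduced divisor on $D$. Let $\xi_l\in U$ and $\psi_l\in H^0(K_D(\Gamma))$ satisfy $\sum_l(\xi_l\,d\psi_l-\psi_l\,d\xi_l)=0$, and set $\eta_i=\sum_l\operatorname{res}_{q_i}(\psi_l)\,\xi_l\in U$. Then $\eta_i\in H^0(K_D(-2q_i))$ for all $i$, and
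$$\sum_{i=1}^n\eta_i(\nu_{q_i})=0\quad\text{for all }\nu\in H^0(\NN_D(-1)).$$
\end{lemma}

\begin{proof}
In a coordinate $z$ centred at $q_i$, the polar part of $\sum(\xi_l\psi_l'-\xi_l'\psi_l)$ is $-\eta_i(0)z^{-2}-2\eta_i'(0)z^{-1}$. This gives the first assertion, and shows that $\sum\xi_l\psi_l\in H^0(K_D^{2})$. By Noether's theorem we can subtract from $\sum\xi_l\otimes\psi_l$ a symmetric tensor in $U\otimes U$ with the same product. This changes neither the hypothesis nor the $\eta_i$, so we may assume $\sum\xi_l\psi_l=0$. Differentiating and using the hypothesis we get $\sum\xi_l'\psi_l=0$. Hence $\sum\xi_l\otimes\psi_l$ is a section of the subbundle $\NN_D(-1)^*\otimes K_D(\Gamma)$ of $U\otimes K_D(\Gamma)$. Pairing it with $\nu$ we obtain a meromorphic differential whose residues are the numbers $\eta_i(\nu_{q_i})$. Their sum is zero.
\end{proof}

\section{Curves with a rational component}\label{s3}

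Attaching lines and rational normal curves is a standard way of constructing curves with general moduli (see \cite{ser}, \cite{hh}, \cite{lar2}). As in \cite{ser}, we also have to deal with curves whose Brill--Noether number is negative, so we prove the statements in the form we need.

For a curve $f:X\rightarrow\PP^r$ set
$$P(f)=H^0(f^*\Omega^1_{\PP^r}\otimes K_X)=\ker\big(V\otimes H^0(K_X\otimes L^{-1})\rightarrow H^0(K_X)\big),$$
and let
$$\mu_f:P(f)\rightarrow H^0(\Omega^1_X\otimes K_X),\qquad \sum\sigma_l\otimes\varphi_l\mapsto\sum\varphi_l\,d\sigma_l,$$
be the natural map. By Serre duality its transpose is the map $\operatorname{Ext}^1(\Omega^1_X,\OO_X)\rightarrow H^1(f^*T_{\PP^r})$. The cokernel of the latter is the obstruction space of the stable map $f$, and its kernel consists of the first order deformations of $X$ to which $f$ extends. We call $f$ \emph{unobstructed} if $\mu_f$ is injective. This is an open condition, and it implies that the deformation space of $f$ is smooth.

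The torsion section of $\Omega^1_X\otimes K_X$ at a node is, as a functional on $\operatorname{Ext}^1(\Omega^1_X,\OO_X)$, the differential of the smoothing parameter of that node. Together with semicontinuity this gives the following.

\begin{lemma}\label{smoothing}
Assume that $f$ is unobstructed and that the image of $\mu_f$ contains no nonzero section supported at a single node. Then a general deformation $f_1$ of $f$ is smooth and unobstructed, with $\dim P(f_1)\leq\dim P(f)$ and $\kappa^{(j)}(f_1)\leq\kappa^{(j)}(f)$ for all $j$. If the image of $\mu_f$ contains no nonzero torsion section, the nodes can be smoothed independently.
\end{lemma}

\begin{lemma}\label{attach}
Let $f:Y\rightarrow\PP^r$ be smooth and unobstructed. Let $h:X=Y\cup R\rightarrow\PP^r$ be obtained by attaching a line at one point, or a line at two points, or a rational normal curve of degree $r$ at $r+2$ points. Then $P(h)=P(f)$, and all the hypotheses of Lemma \ref{smoothing} hold for $h$. If $R$ is a line attached at two general points and $P(f)\neq0$, a general deformation $f_1$ of $h$ satisfies $\dim P(f_1)<\dim P(f)$.
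\end{lemma}

\begin{proof}
In the three cases $K_X|_R$ has degree $-1$, $0$ and $r$. The restriction of $\Omega^1_{\PP^r}$ is $\OO(-2)\oplus\OO(-1)^{r-1}$ on a line and $\OO(-r-1)^r$ on a rational normal curve. So every element of $P(h)$ vanishes on $R$, and $P(h)=P(f)$. Away from the nodes, $\mu_h$ restricts to $\mu_f$ on $Y$. Hence $\mu_h$ is injective even modulo torsion.

Let now $R$ be attached at general points $p,q$, and fix $0\neq\theta\in P(f)$. The value $\theta(p)$ is a nonzero covector at $f(p)$, and it does not annihilate the direction of $R$ because $q$ is general. Take a deformation $F:\mathcal X\rightarrow\PP^r$ of $h$ over a disc, with local equation $xy=t$ at $p$ and $xy=0$ at $q$. Here $R$ is given by $x=t=0$.

If $\dim P$ were constant in this family, $\theta$ would extend to a section $\Theta$ of $F^*\Omega^1_{\PP^r}$ twisted by the relative dualizing sheaf. Since $\Theta$ vanishes on $R$, the quotient $\Theta/t$ restricts to a meromorphic section of $\Omega^1_{\PP^r}|_R\otimes K_X|_R\cong\Omega^1_{\PP^r}|_R$. This section is regular away from $p$; at $q$ one restricts $\Theta$ to the branch $x=0$ before dividing by $t$. Near $p$ we have $\Theta=x\Theta_1$ with $\Theta_1(p)=\theta(p)$, so $\Theta/t=\Theta_1/y$ has a simple pole with coefficient $\theta(p)$. Its image in $H^0(\Omega^1_R(p))$ is therefore nonzero. This is absurd, since $R\cong\PP^1$. So $\dim P$ drops along this deformation, and hence along the general one.
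\end{proof}

\begin{proposition}\label{moves}
\begin{enumerate}
\item If $f$ is a smooth unobstructed curve of genus $g$ and degree $d$ in $\PP^r$, and $j\geq\dim P(f)$, then $\kappa(g+j,r,d+j)\leq\kappa^{(j)}(f)$.
\item If $\rho(g,r,d)\geq0$, then $\kappa(g+r+1,r,d+r)\leq\kappa(g,r,d)$.
\item If $\rho(g,r,d)\geq0$, then $\kappa(g,r,d+1)\leq(\kappa(g,r,d)-2)^+$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove (1) by induction on $j$. If $j=0$, then $H^1(f^*T_{\PP^r})=0$. So $f$ extends to all small deformations of its source, and it lies in the component dominating $\mathcal M_g$. If $j>0$, attach a line at two general points $p,q$. By Lemma \ref{node}, $\K(h)$ consists of the forms in $\K(f)$ singular at $(p,q)$, so $\kappa^{(j-1)}(h)\leq\kappa^{(j)}(f)$. By Lemmas \ref{smoothing} and \ref{attach}, the inductive hypothesis applies to a general deformation of $h$.

For (2) and (3), let $f$ be general, so that $P(f)=0$. To get (2), attach the rational normal curve through $r+2$ general points, smooth, and apply (1) with $j=0$.

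To get (3) we do the same with the line joining a general point $f(p)$ to a general point $[w]\in\PP^r$. The conditions imposed on $\K(f)$ are $\omega(u(p),w)=\omega(u'(p),w)=0$. A given nonzero form does not satisfy them. If $\omega_1,\omega_2$ are independent, then $\omega_1(\cdot,w)$ and $\omega_2(\cdot,w)$ are independent for general $w$. Indeed, two linear maps of rank at least two whose values are everywhere dependent are proportional. The Wronskian of these two sections does not vanish at $p$, so the two conditions are independent on $\langle\omega_1,\omega_2\rangle$.
\end{proof}

\section{Curves with a component of genus four}\label{s4}

In this section $D\subset\PP^3$ is a general canonical curve of genus $4$, and $U=H^0(K_D)$. Since $\NN_D(-1)\cong\OO_D(1)\oplus\OO_D(2)$, the space
$$E=H^0(\NN_D(-1))/U^*$$
has dimension $4+9-4=9$.

At each point $x\in D$ fix a local coordinate. A section $\sigma\in U$ vanishing at $x$ then has a derivative $\sigma'(x)\in\CC$. We call two points $x,y$ \emph{skew} if $H^0(K_D(-2x-2y))=0$, as is the case for a general pair. For skew points let $\pi_{x,y}$ be the unique element of $H^0(K_D(-x-2y))$ with derivative $1$ at $x$. Every $\sigma\in H^0(K_D(-x-y))$ can then be written as
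\begin{equation}\label{basis}
\sigma=\sigma'(x)\,\pi_{x,y}+\sigma'(y)\,\pi_{y,x}.
\end{equation}
If $y$ is skew to both $x$ and $z$, define $v(x,y,z)\in E^*$ by
$$v(x,y,z)(\nu)=\pi_{y,z}(\nu_y-\nu_z)-\pi_{y,x}(\nu_y-\nu_x).$$
This does not depend on the representatives $\nu_x,\nu_y,\nu_z$, and it vanishes for $\nu\in U^*$.

\begin{lemma}\label{span}
For general $x,y\in D$, the vectors $v(x,y,z)$ span $E^*$ as $z$ varies.
\end{lemma}

\begin{proof}
Suppose that all of them annihilate $\nu$. Then $\pi_{y,z}(\nu_y-\nu_z)$ is independent of $z$. After adding a vector of $\hat T_y$ to $\nu_y$ we may assume that it is zero. Let $\tau$ be the section of $\NN_D(-1)$ induced by a vector of $U^*$ lying over the point $y$. For general $z$, the kernel of $\pi_{y,z}$ on $U^*/\hat T_z$ is spanned by $\tau(z)$. Therefore $\nu-\nu_y=\varphi\tau$ for some rational function $\varphi$.

The section $\tau$ vanishes at $z$ exactly when the tangent line at $z$ contains $y$. For $z\neq y$ this means that $2z+y$ belongs to a $g^1_3$, which is impossible because $y$ is general. At $y$ the order of vanishing is $2$, since $y$ is not a flex. So $\varphi\in H^0(\OO_D(2y))=\CC$, and $\nu\in U^*$.
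\end{proof}

The following is the main technical statement of the paper.

\begin{proposition}\label{mixed}
Let $W'$ be a vector space of dimension $N\geq4$, let $C$ be an irreducible nondegenerate curve in the projective space of lines of $W'$, and let $0\leq 3k\leq N-3$. Let $(p_i,q_i)$, $1\leq i\leq N+1+k$, be general points of $C\times D$. Let $T_i\subset W'$ be the subspace corresponding to the tangent line at $p_i$, and choose nonzero vectors $a_i\in T_i$ over $p_i$ with $a_1+\dots+a_{N+1}=0$. Then the linear maps $F:W'\rightarrow U$ such that
\begin{gather}
F(T_i)\subset H^0(K_D(-q_i)),\quad F(a_i)\in H^0(K_D(-2q_i))\qquad(1\leq i\leq N+1+k),\label{c1}\\
\sum_{i=1}^{N+1}F(a_i)(\nu_{q_i})=0\qquad\text{for all }\nu\in H^0(\NN_D(-1))\label{c2}
\end{gather}
form a space of dimension at most $(N-12-3k)^+$.
\end{proposition}

\begin{proof}
The dimension in question is upper semicontinuous in the data $(a_i,T_i,q_i)$ and invariant under $GL(W')$. So it suffices to bound it for one limit of such data.

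\medskip\noindent\textbf{Degeneration to a chain of lines.}
Near a general point of $C$ we can choose a coordinate $z$, a lifting $u$ and a basis $w_1,\dots,w_N$ of $W'$ with $u(z)=\sum_jz^{N-j}(1+O(z))w_j$. Let $G_t w_j=t^{j(j-1)/2}w_j$, and fix $1\leq i\leq N-1$. The coefficient of $w_j$ in $G_tu(\zeta t^i)$ has order $i(N-j)+j(j-1)/2$ in $t$, which is minimal exactly for $j=i,i+1$. After division by a power of $t$, the vector $G_tu(\zeta t^i)$ thus tends to $\zeta^{N-i-1}(\zeta w_i+w_{i+1})$, locally uniformly in $\zeta$.

Put $\Lambda_i=\langle w_i,w_{i+1}\rangle$. It follows that every finite collection of pairs, each consisting of some $\Lambda_i$ and a point of the corresponding line, is a limit of tangent lines and points of contact of the curves $G_tC$. (The coordinate points are reached by a further limit.) With $w_0=w_{N+1}=0$, we take
$$a_i=w_i-w_{i-1}\ \ (1\leq i\leq N+1),\qquad T_1=\Lambda_1,\quad T_i=\Lambda_{i-1}\ \ (2\leq i\leq N),\quad T_{N+1}=\Lambda_{N-1},$$
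$$a_{N+1+j}=w_{3j+1},\qquad T_{N+1+j}=\Lambda_{3j}\qquad(1\leq j\leq k).$$
The only linear relation among $a_1,\dots,a_{N+1}$ is that their sum is zero. Hence the normalized vectors of the statement can be chosen to converge to these.

\medskip\noindent\textbf{The first $N+1$ points.}
Let $q_2,\dots,q_N$ be general. Let $q_1\neq q_3$ be a second point of the divisor through $q_3$ in the moving part of the pencil $|K_D(-2q_2)|$. Then $(q_1,q_2)$ is a general pair, hence skew, and $\pi_{q_3,q_2}(q_1)=0$. Moreover $\pi_{q_2,q_3}(q_1)\neq0$, since otherwise the general secant through $q_2,q_3$ would be a trisecant. In the same way choose $q_{N+1}$ skew to $q_N$, with $\pi_{q_{N-1},q_N}(q_{N+1})=0$ and $\pi_{q_N,q_{N-1}}(q_{N+1})\neq0$.

Let $F$ satisfy \eqref{c1} and put $\sigma_i=F(w_i)$. For $1\leq i\leq N+1$, the sections $\sigma_{i-1}$ and $\sigma_i$ vanish at $q_i$ and have the same derivative $\lambda_i$ there. In particular $\lambda_1=\lambda_{N+1}=0$. By \eqref{basis},
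\begin{equation}\label{sigma}
\sigma_i=\lambda_i\,\pi_{q_i,q_{i+1}}+\lambda_{i+1}\,\pi_{q_{i+1},q_i}\qquad(1\leq i\leq N).
\end{equation}
Since $w_2\in T_1$ and $w_{N-1}\in T_{N+1}$, we also have $\sigma_2(q_1)=\sigma_{N-1}(q_{N+1})=0$. By our choices this says that $\lambda_2=\lambda_N=0$. So $F$ is determined by $\lambda_3,\dots,\lambda_{N-1}$.

\medskip\noindent\textbf{The remaining $k$ points.}
For $1\leq j\leq k$ let $y=q_{N+1+j}$ be general. Condition \eqref{c1} reads
$$\sigma_{3j}(y)=\sigma_{3j+1}(y)=\sigma'_{3j+1}(y)=0.$$
No nonzero section of the pencil $H^0(K_D(-q_{3j+1}-q_{3j+2}))$ has a double zero at a general point. Hence $\sigma_{3j+1}=0$, that is, $\lambda_{3j+1}=\lambda_{3j+2}=0$. Then $\sigma_{3j}(y)=0$ and \eqref{sigma} give $\lambda_{3j}=0$. We are left with the $N-3-3k$ unknowns $\lambda_{3k+3},\dots,\lambda_{N-1}$.

\medskip\noindent\textbf{The residue conditions.}
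By \eqref{sigma}, the left hand side of \eqref{c2} equals
$$\sum_{i=1}^N\sigma_i(\nu_{q_i}-\nu_{q_{i+1}})=\sum_{i=3k+3}^{N-1}\lambda_i\,v(q_{i-1},q_i,q_{i+1})(\nu).$$
The vector $v(q_{i-1},q_i,q_{i+1})$ involves the general point $q_{i+1}$, which does not occur in the preceding vectors. By Lemma \ref{span} it lies outside their span, unless they already span $E^*$. So \eqref{c2} imposes $\min\{9,N-3-3k\}$ independent conditions, and the proposition follows.
\end{proof}

For $s\geq1$ and $N\geq4$, let $\kappa_{s,N}$ and $e_{s,N}$ be the values of $\kappa$ and $e$ at
$$(g,r,d)=\big(sN,\ N-1,\ (s+1)(N-1)\big).$$
These are the series with $\rho=0$, $h^0(L)=N$ and $h^1(L)=s$.

\begin{proposition}\label{step}
Let $s\geq1$ and $N\geq4s$. For every integer $k$ with $0\leq k\leq4s$ and $3k\leq N-3$,
$$\kappa_{s+1,N+4}\leq(\kappa_{s,N}-12s+3k)^++(N-12-3k)^+.$$
\end{proposition}

\begin{proof}
Let $C$ be a very general curve of genus $sN$, and let $L'$ be a line bundle of degree $(s+1)(N-1)$ on it such that $V'=H^0(L')$ has dimension $N$. Put $W'=V'^*$ and choose $p_i,q_i,a_i$ as in Proposition \ref{mixed}. Let $X=C\cup D$ be obtained by identifying $p_i$ with $q_i$ for $i\leq N+1$, and put $\Gamma=q_1+\dots+q_{N+1}$. Glue $L'$ and $K_D(\Gamma)$ into a line bundle $L$ on $X$, trivializing their fibres by $a_i$ and by the residue. Then
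$$V:=H^0(X,L)=\{(\sigma,\psi)\in V'\oplus H^0(K_D(\Gamma)):\ \operatorname{res}_{q_i}\psi=\sigma(a_i)\text{ for }i\leq N+1\}.$$
The only relation among $a_1,\dots,a_{N+1}$ is $\sum a_i=0$. So $V\rightarrow H^0(K_D(\Gamma))$ is an isomorphism, and there is an exact sequence
$$0\rightarrow U\rightarrow V\rightarrow V'\rightarrow0.$$
We obtain a curve $f:X\rightarrow\PP^{N+3}$ of genus $(s+1)(N+4)-4s$ and degree $(s+2)(N+3)-4s$.

\medskip\noindent\textbf{Smoothing of $f$.}
By Riemann--Roch, $M=H^0(K_X\otimes L^{-1})$ has dimension $s+1$. The bundle $K_X\otimes L^{-1}$ is trivial on $D$, and its sections vanishing on $D$ form the space $M'=H^0(K_C\otimes L'^{-1})$, of dimension $s$. So $M=M'\oplus\CC\varphi_0$ with $\varphi_0|_D=1$. Write an element of $P(f)$ as $\tau\otimes\varphi_0+\theta$, with $\tau\in V$ and $\theta\in V\otimes M'$. Restriction to $D$ gives $\tau=0$. Restriction to $C$ and Petri's condition then give $\theta\in U\otimes M'$. Hence
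$$P(f)=U\otimes M',\qquad\dim P(f)=4s.$$

For $\xi\in U$ and $\varphi\in M'$, the section $\mu_f(\xi\otimes\varphi)=\varphi\,d\xi$ is supported at the nodes. At the $i$-th node it equals $\varphi(p_i)\xi(q_i)\,x\,dy$ in suitable trivializations, where $x$ and $y$ are coordinates on $C$ and $D$, and $\varphi$ and $\xi$ are evaluated as sections of $K_C\otimes L'^{-1}$ and $K_D$. Thus $\mu_f$ is the evaluation of the $4s$-dimensional space $H^0((K_C\otimes L'^{-1})\boxtimes K_D)$ at $N+1$ general points of $C\times D$. As $N\geq4s$, evaluation at any $N$ of them is injective. So the first part of Lemma \ref{smoothing} applies, and Proposition \ref{moves}(1) with $j=4s$ gives
$$\kappa_{s+1,N+4}\leq\kappa^{(4s)}(f).$$

\medskip\noindent\textbf{The kernel of the Gaussian map.}
Let $\mathcal F\subset\K(f)$ be the space of forms singular at $4s-k$ general pairs in $C\times C$ and at the $k$ pairs $(p_i,q_i)\in C\times D$ with $i>N+1$. Then $\kappa^{(4s)}(f)\leq\dim\mathcal F$. By Lemma \ref{double}, the image of $\mathcal F$ in $\wedge^2V'$ has dimension at most $(\kappa_{s,N}-3(4s-k))^+$.

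An element of the kernel of $\mathcal F\rightarrow\wedge^2V'$ has the form $\omega=\sum\xi_l\wedge(\sigma_l,\psi_l)$ with $\xi_l\in U$. It determines the linear map
$$F:W'\rightarrow U,\qquad F(w)=\omega(\cdot,w)=\sum\sigma_l(w)\,\xi_l,$$
where $W'$ is identified with the annihilator of $U$ in $V^*$. If $F=0$, then $\omega\in\wedge^2U$ lies in the kernel of the canonical Gaussian map of $D$, so $\omega=0$ by Theorem \ref{canonical}. By Proposition \ref{mixed} it remains to check that $F$ satisfies \eqref{c1} and \eqref{c2}.

For $i\leq N+1$ we have $F(a_i)=\sum\operatorname{res}_{q_i}(\psi_l)\xi_l$. So Lemma \ref{residue} gives $F(a_i)\in H^0(K_D(-2q_i))$ and \eqref{c2}. At the $i$-th node $T_i=\langle a_i,u_x\rangle$. Moreover $\omega(u_y,u_x)$ is the derivative at $q_i$ of $F(u_x)$ as a section of $K_D(\Gamma)$, that is, its value at $q_i$ as a section of $K_D$. This vanishes by Lemma \ref{node}, so \eqref{c1} holds for $i\leq N+1$. For $i>N+1$, condition \eqref{c1} says exactly that $\omega$ is singular at $(p_i,q_i)$.
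\end{proof}

\section{Gaussian maps of special linear series}\label{s5}

In this section $s=g-d+r\geq1$ and $N=r+1\geq4$. A direct computation gives
$$e(g,r,d)=e_{s,N}-3\rho,\qquad 2e_{s,N}=N(N-6s-5)+4s+6.$$
It follows that
\begin{equation}\label{signs}
e_{s,N}\leq-4s\ \text{ if }N\leq6s+3,\qquad e_{s,6s+4}=1-s,\qquad e_{s,N}\geq2s+3\ \text{ if }N\geq6s+5,
\end{equation}
and that
\begin{equation}\label{sum}
e_{s+1,N+4}=(e_{s,N}-12s)+(N-12).
\end{equation}
Applying Proposition \ref{moves}(1) and Lemma \ref{double} to a very general curve of genus $sN$, we get
\begin{equation}\label{rho}
\kappa(g,r,d)\leq(\kappa_{s,N}-3\rho)^+.
\end{equation}
So we begin with the case $\rho=0$.

\begin{proposition}\label{castelnuovo}
For all $s\geq2$ and $N\geq4$ we have $\kappa_{s,N}=e_{s,N}^+$.
\end{proposition}

\begin{proof}
By Theorem \ref{canonical} the equality holds for $s=1$ and $N\neq9,11$. Fix $s\geq1$, assume the proposition for $s$ if $s\geq2$, and let $n\geq4$. We have to prove that $\kappa_{s+1,n}\leq e_{s+1,n}^+$.

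If $n\leq6s+4$ and $(s,n)\neq(1,9)$, then $\kappa_{s,n}=0$ by \eqref{signs}, and $\kappa_{s+1,n}=0$ by Proposition \ref{moves}(2).

In the other cases put $N=n-4$. Then $N\geq6s+1$ or $(s,N)=(1,5)$, so $N\geq4s$. If $N\leq11$, then $s=1$ and $\kappa_{1,N}\leq6$. Proposition \ref{step} with $k=0$ then gives $\kappa_{2,n}=0$.

Assume $N\geq12$, so that $\kappa_{s,N}=e_{s,N}^+$. Set $\alpha=e_{s,N}-12s$ and $\beta=N-12\geq0$. By \eqref{sum} we have $\alpha+\beta=e_{s+1,n}$, and Proposition \ref{step} becomes
\begin{equation}\label{ab}
\kappa_{s+1,n}\leq(\alpha+3k)^++(\beta-3k)^+\qquad(0\leq k\leq4s,\ \ 3k\leq \beta+9).
\end{equation}

If $N\leq6s+6$, take $k=\lceil\beta/3\rceil\leq2s-2$. Then $\beta-3k\leq0$ and $\alpha+3k=e_{s+1,n}+(3k-\beta)$. For $N=6s+6$ we have $3k=\beta$ and $e_{s+1,n}=-s$. For smaller $N$ we have $3k-\beta\leq2$ and $e_{s+1,n}\leq-4(s+1)$. In both cases \eqref{ab} gives $\kappa_{s+1,n}=0$.

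If $N\geq6s+7$, take $k=\min\{4s,\lfloor\beta/3\rfloor\}$, so that $\beta-3k\geq0$. If $k=4s$, then $\alpha+3k=e_{s,N}>0$. Otherwise $\alpha+3k\geq e_{s+1,n}-2>0$. So \eqref{ab} gives $\kappa_{s+1,n}\leq\alpha+\beta=e_{s+1,n}$.
\end{proof}

Since the canonical series in genus $11$ is exceptional, \eqref{rho} only gives $\kappa(12,10,21)\leq3$, whereas the expected value is $2$. The missing condition comes from the $K3$ surface containing the curve of genus $11$. We use three known facts. A general curve of genus $11$ is a hyperplane section of a general polarized $K3$ surface $(S,H)$ of degree $20$ (\cite{mm}). If moreover $\operatorname{Pic}S=\mathbb ZH$, then $H^i(\Omega^1_S(2H))=0$ for $i>0$ (\cite[Theorem 3.3]{tot}), and $S$ has no nontrivial birational automorphism (\cite[Chapter 15, Corollary 2.12]{huy}).

\begin{lemma}\label{eleven}
Let $Y$ be a general canonical curve of genus $11$, let $\K$ be the kernel of its Gaussian map, and let $p,q\in Y$ be general. There is $\nu\in H^0(\NN_Y(-1))$ such that the four functionals
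\begin{equation}\label{four}
\omega(u(p),u(q)),\quad\omega(u'(p),u(q)),\quad\omega(u(p),u'(q)),\quad\omega(\nu_p-\nu_q,u(q))
\end{equation}
are linearly independent on $\K$.
\end{lemma}

\begin{proof}
Let $S\subset\PP^{11}$ be a very general $K3$ surface of degree $20$, and let $Y$ be a general hyperplane section. Let $\tilde\K$ be the kernel of the Gaussian map $\wedge^2H^0(H)\rightarrow H^0(\Omega^1_S(2H))$. The source has dimension $66$ and the target has dimension $(2H)^2-20=60$. The kernel of $\wedge^2H^0(H)\rightarrow\wedge^2H^0(K_Y)$ consists of decomposable tensors, so $\tilde\K$ injects into $\K$. As $\dim\K=6$, we get $\tilde\K\cong\K$.

Let $\phi:S\times S\dashrightarrow\PP^5$ be the map defined by $\tilde\K$, and put $\phi_q=\phi(\cdot,q)$ for general $q$. By \eqref{rho} we have $\kappa(11,9,19)=0$, so the Gaussian map of $K_Y(-q)$ is injective. This means that $\omega\mapsto\omega(\cdot,u(q))$ is injective on $\K$. Hence $\phi_q$ is given by a five-dimensional linear subsystem of $|H|$. Its members are reduced and irreducible, and they have multiplicity at least $3$ at $q$, by the argument for \eqref{triple}. So the image of $\phi_q$ is a nondegenerate surface $\Sigma_q\subset\PP^5$, and
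$$4\deg\phi_q\leq\deg\Sigma_q\cdot\deg\phi_q\leq20-9.$$
Since $S$ has no birational involution, $\phi_q$ is birational onto $\Sigma_q$.

If the image of $\phi$ were a surface, $\phi_q^{-1}\circ\phi_{q'}$ would be a birational automorphism of $S$ for general $q,q'$. Then $\phi_q=\phi_{q'}$, and the linear system defining $\phi_q$ would have the general point $q'$ as a base point. So $d\phi$ has rank at least $3$ at a general $(p,q)$, and it is injective on $T_pS$. For a general hyperplane section $Y$ through $p$ and $q$, it is therefore injective on $T_pS\oplus T_qY$.

Write $H^0(H)^*=H^0(K_Y)^*\oplus\CC w$. For $y\in Y$ the affine tangent space to $S$ is $\hat T_y\oplus\CC(w+\nu_y)$ for some $\nu_y\in H^0(K_Y)^*$, unique modulo $\hat T_y$. This defines $\nu\in H^0(\NN_Y(-1))$. The injectivity of $d\phi$ on $T_pS\oplus T_qY$ says that the first three functionals in \eqref{four} and $\tilde\omega(w+\nu_p,u(q))$ are independent on $\tilde\K$. Since $\tilde\omega(w+\nu_q,u(q))=0$ for $\tilde\omega\in\tilde\K$, the last one equals $\omega(\nu_p-\nu_q,u(q))$. Independence is an open condition on $(S,Y,p,q)$, so the lemma follows.
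\end{proof}

\begin{proposition}\label{twelve}
We have $\kappa(12,10,21)=2$.
\end{proposition}

\begin{proof}
Let $Y,p,q,\nu$ be as in Lemma \ref{eleven}. Let $X$ be obtained from $Y$ by identifying $p$ and $q$, and let $f$ be its canonical map. For a smooth point $x\in X$ put
$$\K_x=\K(f)\cap\wedge^2H^0(K_X(-x)).$$
A general $g^{10}_{21}$ in genus $12$ is the canonical series minus a point. So by semicontinuity it suffices to show that $\dim\K_x\leq2$ for some $x$.

Write $H^0(K_X)=H^0(K_Y)\oplus\CC\psi$, where $\psi$ has residue $1$ at $p$ and $-1$ at $q$. Let $\theta=\omega+\xi\wedge\psi\in\K_x$, with $\omega\in\wedge^2H^0(K_Y)$ and $\xi\in H^0(K_Y)$. By Lemma \ref{residue}, $\xi$ annihilates $\hat T_p$, $\hat T_q$ and $\nu_p-\nu_q$. Let $u$ be a local lifting of the canonical map of $Y$. On $H^0(K_Y)$, the derivatives of a lifting of $f$ along the two branches at the node are nonzero multiples of $u(p)$ and $u(q)$. So Lemma \ref{node} gives $\omega(u(p),u(q))=0$. Finally, $\theta\in\wedge^2H^0(K_X(-x))$ implies
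\begin{equation}\label{contract}
\omega(\cdot,u(x))=-\psi(x)\,\xi .
\end{equation}
For $x$ near $q$, in a local coordinate, we conclude that
$$\omega(u(p),u(q))=\omega(u'(p),u(x))=\omega\Big(u(p),\frac{u(x)-u(q)}{x-q}\Big)=\omega(\nu_p-\nu_q,u(x))=0.$$

Suppose that $\dim\K_x\geq3$ for all $x$, and take a limit of three-dimensional subspaces of $\K_x$ as $x\rightarrow q$. Since $\psi(x)\rightarrow\infty$, \eqref{contract} shows that $\xi=0$ on the limit. So the limit is a three-dimensional subspace of $\K$ on which the four functionals \eqref{four} vanish. As $\dim\K=6$, this contradicts Lemma \ref{eleven}.
\end{proof}

We can now complete the special case.

\begin{theorem}\label{special}
If $g-d+r\geq1$ and $\rho\geq0$, then $\kappa(g,r,d)=e(g,r,d)^+$, except for $(g,r,d)=(9,8,16)$ and $(11,10,20)$, where $\kappa=e^++1$.
\end{theorem}

\begin{proof}
If $(s,N)\neq(1,9),(1,11)$, this follows from \eqref{rho}, Theorem \ref{canonical} and Proposition \ref{castelnuovo}. For the two remaining pairs, $\rho=0$ gives the stated exceptions. By \eqref{rho}, $\kappa=0$ if $N=9$ and $\rho\geq1$, or if $N=11$ and $\rho\geq2$. The case $N=11$, $\rho=1$ is Proposition \ref{twelve}.
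\end{proof}

\begin{corollary}\label{rhozero}
Let $s\geq2$ and let $C$ be a general curve of genus $s(r+1)$. The Gaussian map of every $g^r_{r(s+1)}$ on $C$ is injective if $r\leq 6s+3$ and surjective if $r\geq 6s+4$.
\end{corollary}

\begin{proof}
The unique dominant component of the space of these series is generically finite over $\mathcal M_g$. Hence its proper closed subsets do not dominate $\mathcal M_g$. Now apply Theorem \ref{special} and \eqref{signs}.
\end{proof}

\section{Gaussian maps of nonspecial linear series}\label{s6}

The nonspecial case is more elementary. It rests on the classical case of the plane in the theorem of Alexander and Hirschowitz \cite{ah}: the forms of degree $m$ on $\PP^2$ singular at $g$ general points form a space of dimension $\big(\binom{m+2}{2}-3g\big)^+$, except for $(m,g)=(2,2)$ and $(4,5)$, where the dimension is $1$.

\begin{theorem}\label{nonspecial}
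If $d\geq g+r$, then $\kappa(g,r,d)=e(g,r,d)^+$, except for $(g,r,d)=(2,5,7)$, where $e=0$ and $\kappa=1$.
\end{theorem}

\begin{proof}
Assume first that $d=g+r$, so that $e=\binom{r-1}{2}-3g$. Let $f$ be the rational normal curve in $\PP^r$. By \eqref{triple}, $\K(f)$ consists of the products $(x-y)^3Q(x,y)$, where $Q$ is a symmetric polynomial of degree at most $r-3$ in each variable. These $Q$ are the forms of degree $r-3$ on the symmetric square $\PP^2$ of $\PP^1$. A general pair corresponds to a general point of $\PP^2$, at which the quotient map is \'etale. So Proposition \ref{moves}(1) with $j=g$ gives $\kappa=e^+$, except possibly for $(g,r,d)=(2,5,7)$ and $(5,7,12)$, where it gives $\kappa\leq1$.

Let $C$ have genus $2$ and let $L$ have degree $7$. Write $L=K_C^{2}\otimes A$, so that $\deg A=3$ and $h^0(A)=2$. For a line bundle $B$ whose sections have basis $\sigma,\tau$, put $\delta_B(x,y)=\sigma(x)\tau(y)-\tau(x)\sigma(y)$. Then $\delta_{K_C}^2\delta_A$ is a nonzero skew section of $L\boxtimes L$ vanishing to order $3$ on the diagonal. Hence $\kappa(2,5,7)=1$.

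For the case $(5,7,12)$, let $C$ be a very general curve of genus $4$ and let $L$ be general of degree $11$. We already know that $\kappa(4,7,11)=3$. Suppose that $L\cong A^{2}(G+3y)$, with $h^0(A)\geq2$ and $G\geq0$. Then either $\deg A=3$ and $\deg G=2$, or $\deg A=4$ and $G=0$. Since $\dim W^1_3(C)=0$ and $\dim W^1_4(C)=2$, such line bundles $L$ depend on at most three parameters, so they are not general. Thus Lemma \ref{double} applies, and Proposition \ref{moves}(1) with $j=1$ gives $\kappa(5,7,12)=0$.

Finally, $e(g,r,d+1)=e(g,r,d)-2$. So the cases $d>g+r$ follow from Proposition \ref{moves}(3) by induction on $d$; note that it gives $\kappa(2,5,8)=0$.
\end{proof}

Theorems \ref{special} and \ref{nonspecial} together prove Theorem \ref{main}.

\begin{remark}
The complete nonspecial series with $e=0$ are those defining the loci $\mathfrak{Wahl}_{g,n}\subset\mathcal M_{g,n}$ of \cite{far2}, with $n=d$. By Theorem \ref{nonspecial} the pair $(g,n)=(2,7)$ has to be excluded there, since the degeneracy locus is then the whole moduli space, and it is the only such pair.
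\end{remark}

\begin{corollary}\label{conormal}
Let $C\subset\PP^r$, $r\geq3$, be a general curve of genus $g$ embedded by a general $g^r_d$, with $\rho\geq0$ and $d\leq g+r$. Then
$$h^0(\NN_C^*(2))=\left(\binom{r+2}{2}-2d+g-1\right)^++\left(\binom{r+1}{2}-2d-g+1\right)^+,$$
except in the three cases of Theorem \ref{main}, where the dimension is larger by one.
\end{corollary}

\begin{proof}
The curve is linearly normal, so the Euler sequence gives $H^0(\Omega^1_{\PP^r}(2)|_C)=I_2\oplus\wedge^2V$, where $I_2$ is the space of quadrics containing $C$. The map to $H^0(K_C\otimes L^2)$ is zero on $I_2$ and equals $\gamma_V$ on $\wedge^2V$. Hence $H^0(\NN_C^*(2))=I_2\oplus\ker\gamma_V$. By the maximal rank theorem for quadrics (\cite{bal}, \cite{jp}), $\dim I_2$ is the first term of the formula. Theorem \ref{main} gives the second.
\end{proof}

\end{document}
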